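\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\PP}{\mathcal P}
\newcommand{\DD}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\SSS}{\mathcal S}
\newcommand{\ez}{{\bf e}_z}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Leapfrogging for all time]{Leapfrogging of vortex rings for all time in the 3-dimensional incompressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Leapfrogging of thin coaxial vortex rings has been justified over finite time intervals, and for all time only for special periodic solutions. We prove that, counted along vortex lines, it never stops. Take any $k\ge2$ coaxial rings of equal circulation and thickness $\ve$, with arbitrary bounded nonnegative profiles, at mutual distances $O(|\log\ve|^{-1/2})$. Then the mean net number of times that lines of one ring pass through lines of another is at least $c|\log\ve|\,t-C$ for every $t\ge0$. In any time window where this number stays bounded, however late, the rings follow the classical leapfrogging system. The proof rests on a monotonicity formula that involves Menger curvature.
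\end{abstract}

\maketitle

\section{Introduction}

We study the Euler equations
\[
{\bf u}_t+({\bf u}\cdot\nabla){\bf u}=-\nabla p,\qquad \operatorname{div}{\bf u}=0\quad\text{in }\R^3,
\]
for axisymmetric flows without swirl. Write $x=(z,r)$ for a point of the half-plane $\Sigma=\R\times(0,\infty)$, $u=(u^z,u^r)$ for the velocity, and $\omega=\partial_zu^r-\partial_ru^z$. The equations become
\begin{equation}\label{euler}
(\partial_t+u\cdot\nabla)\frac\omega r=0,\qquad u=\frac1r(\partial_r\Psi,-\partial_z\Psi),\qquad \Psi(x)=\frac1{2\pi}\int_\Sigma\GG(x,y)\,\omega(y)\,dy,
\end{equation}
where, for $y=(z',r')$,
\[
\GG(x,y)=\sqrt{rr'}\,F\Big(\frac{|x-y|^2}{rr'}\Big),\qquad F(s)=\int_0^\pi\frac{\cos\vartheta\,d\vartheta}{\sqrt{2-2\cos\vartheta+s}}.
\]
Bounded data with compact support in $\Sigma$ generate a unique global solution, which is smooth if the data are \cite{UY,Dan}. The flow of $u$ transports the measure $\omega\,dx$. The energy $\iint\GG\,\omega\,\omega$ and the impulse $\int r^2\omega$ are conserved. A particle in $\Sigma$ represents a circular vortex line in $\R^3$.

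In 1858 Helmholtz \cite{H} predicted that two similar coaxial rings overtake each other in turn, the rear one shrinking and slipping through the front one. D\'avila, del Pino, Musso and Wei \cite{DDMW} constructed smooth solutions with this behavior for any prescribed finite number of passages. They remark that the pattern is not expected to survive as $t\to\infty$, because cores are expected to deform and mix. The present paper identifies a form of leapfrogging that does survive, for all time and for all data in the natural class.

\subsection*{Interacting vortex rings}
Let $L=|\log\ve|$, $V=L/2$, $x^\perp=(-r,z)$ and $K(x)=x^\perp/|x|^2$. A ring of circulation $2\pi$, thickness $\ve$ and radius $r$ travels with speed close to $L/(2r)$. Consider $k$ such rings centered at $(Vt,1)+L^{-1/2}q_j$. In the time $\tau=Lt$ one formally finds
\begin{equation}\label{ode}
\frac{dq_i}{d\tau}=\sum_{j\ne i}K(q_i-q_j)-\frac{q_i^r}2\,\ez .
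\end{equation}
Up to normalization this is the leapfrogging system of \cite{DDMW,JS}. It conserves the Hamiltonian $-\sum_{i<j}\log|q_i-q_j|-\frac14\sum_j(q_j^r)^2$.

Fix $k\ge2$ and $A\ge1$. We consider all initial data $\omega(0)=\omega_1(0)+\dots+\omega_k(0)$ with
\begin{equation}\label{data}
0\le\omega_j(0)\le\frac A{\ve^2},\qquad \int\omega_j(0)=2\pi,\qquad \operatorname{supp}\omega_j(0)\subset B(P_j,A\ve),\qquad |P_j-(0,1)|\le\frac A{\sqrt L}.
\end{equation}
The $j$-th ring at time $t$ is the probability measure $\mu_j(t)$ obtained by transporting $\frac1{2\pi}\omega_j(0)\,dx$ with the flow.

We count passages as follows. For two distinct particles $x(t),y(t)$, let $\theta(t)$ be a continuous determination of the polar angle of $x-y$ in the $(z,r)$-plane, and let
\[
m(t)=\Big\lfloor\frac{\theta(t)+\pi/2}{2\pi}\Big\rfloor .
\]
This integer goes up by one when the circle $x$ overtakes the circle $y$ by passing through its interior. It goes down by one when $x$ falls back through $y$. Oscillations back and forth therefore cancel.

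We discount passages through circles that have shrunk to less than a quarter of their initial radius. Fix a smooth nondecreasing $\chi$ with $\chi(r)=r^4$ for $r\le\frac18$ and $\chi=1$ for $r\ge\frac14$. The \emph{net number of passages} of $x$ through $y$ is
\[
n(t;x,y)=\int_0^t\chi(r_y)\,dm:=\big[\chi(r_y)\,m\big]_0^t-\int_0^tm\,\frac d{ds}\chi(r_y)\,ds .
\]
It equals $m(t)-m(0)$ as long as $r_y\ge\frac14$. Its averages are
\[
N_{ij}(t)=\iint n(t;x,y)\,d\mu_i(0)(x)\,d\mu_j(0)(y),\qquad N(t)=\sum_{i\ne j}N_{ij}(t).
\]

\begin{theorem}\label{teo1}
There exist $\ve_0,c,C>0$, depending only on $k$ and $A$, such that for $0<\ve<\ve_0$ every solution of \eqref{euler} with data \eqref{data} satisfies
\begin{equation}\label{main}
N(t_2)-N(t_1)\ \ge\ c\,|\log\ve|\,(t_2-t_1)-C\qquad\text{for all }\ 0\le t_1\le t_2<\infty .
\end{equation}
If $k=2$, the same bound holds for each of $N_{12}$ and $N_{21}$. Moreover, for some $i\neq j$, the pairs of vortex lines with
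\[
\limsup_{t\to\infty}\frac{n(t;x,y)}t\ge\frac{c}{2k^2}\,|\log\ve|
\]
form a set of positive $\mu_i(0)\otimes\mu_j(0)$-measure. For these pairs, $x$ passes through $y$ infinitely often.
\end{theorem}

The order $|\log\ve|$ is that of the frequencies of \eqref{ode}. The next result says that the only alternative to the motion \eqref{ode} is a much larger number of passages. It places no restriction on the starting time.

\begin{theorem}\label{teo2}
Consider solutions with data \eqref{data} along a sequence $\ve\to0$, arbitrary times $t_\ve\ge0$, and $T>0$. Assume that $N(t_\ve+T/L)-N(t_\ve)$ is bounded above. Then, along a subsequence, there are $z_\ve\in\R$ and a collision-free solution $q$ of \eqref{ode} on $[0,T]$ with the following property. The image of $\mu_j(t_\ve+\tau/L)$ under
\[
x\mapsto\sqrt L\,\big(x-(z_\ve+\tau/2,1)\big)
\]
converges weakly to $\delta_{q_j(\tau)}$, uniformly for $\tau\in[0,T]$.
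\end{theorem}

Some comments on these results and on earlier work are in order.

\medskip
$\cdot$ The solutions of \cite{DDMW} have specially prepared cores and are described for $t\le T/L$. Donati, Hientzsch, Lacave and Miot \cite{DHLM} treat data of the type \eqref{data} for a fraction of a period. Butt\`a, Cavallaro and Marchioro \cite{BCM} obtain several passages for rings of large radius. Jerrard and Smets \cite{JS} treat the Gross--Pitaevskii equation.

\medskip
$\cdot$ Two kinds of results are global in time. Garc\'ia, Hassainia and Hmidi \cite{GHH} construct special time-periodic pairs of rings, following the planar work \cite{HHM}. Guo, Jeong and Zhao \cite{GJZ} treat general data for a single ring. To our knowledge, Theorem \ref{teo1} is the first all-time result on leapfrogging for general data, and the first for smooth solutions.

\medskip
$\cdot$ We do \emph{not} prove that the cores stay distinct forever. The rings might merge, or exchange part of their vorticity and then drift apart. Theorem \ref{teo1} holds in those cases too, but the passages may then be performed by a small fraction of the lines. The measure of the set in its last assertion is not bounded below uniformly in $\ve$. Whether a smooth solution can keep distinct leapfrogging cores for all time remains open.

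\medskip
$\cdot$ We use several known tools. The three-point identity in Lemma \ref{ident} is Melnikov's \cite{M,MV}, from the theory of analytic capacity. The symmetrization of the self-induced velocity is that of Delort and Schochet \cite{De,S}. Concentration of the cores by the energy follows \cite{T,BeCM,DHLM}. Averaged winding is used to study the long-time behavior of planar flows near stable steady states in \cite{DEJ}. The new point is that Melnikov's identity makes the mutual winding of two positive vortices monotone, with no stability assumption.

\section{Scheme of the proof and organization of the paper}

For a finite measure $\alpha\geq0$ with bounded, compactly supported density, let $|\alpha|$ be its mass and $u_\alpha=K*\alpha$ its planar velocity. Let $\mathsf c(x,y,y')$ be the Menger curvature, that is, the inverse radius of the circle through the three points. It is twice the sine of any angle of the triangle divided by the opposite side. Set
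\[
M_\alpha(x)=\frac14\iint\mathsf c(x,y,y')^2\,d\alpha(y)\,d\alpha(y').
\]

\begin{lemma}\label{ident}
For every Lipschitz vector field $f$,
\begin{equation}\label{sym}
\int f\cdot u_\alpha\,d\alpha=\frac12\iint(f(x)-f(y))\cdot K(x-y)\,d\alpha\,d\alpha,
\end{equation}
and this is at most $\operatorname{Lip}(f)\,|\alpha|\,\alpha(\operatorname{supp}f)$ in absolute value. Moreover, for every $x$,
\begin{equation}\label{mel}
\int(u_\alpha(x)-u_\alpha(y))\cdot K(x-y)\,d\alpha(y)=\frac12|u_\alpha(x)|^2+M_\alpha(x).
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{sym} holds because $K$ is odd. Put $a_x=K(x-y)\cdot K(x-y')$, and define $a_y,a_{y'}$ by permuting the points. Melnikov's identity, a consequence of the law of sines, reads $a_x+a_y+a_{y'}=\mathsf c^2/2$. The left side of \eqref{mel} equals
\[
\iint(a_x+a_y)\,d\alpha\,d\alpha=\frac12\iint\big(a_x+(a_x+a_y+a_{y'})\big)\,d\alpha\,d\alpha.\qedhere
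\]
\end{proof}

\subsection*{The planar model}
The angle between two particles satisfies $\dot\theta=(\dot x-\dot y)\cdot K(x-y)$. Consider two vortices $\alpha,\beta\ge0$ moved by the planar velocity $u_\alpha+u_\beta$. By \eqref{mel},
\[
\iint\dot\theta\,d\alpha\,d\beta=\int\Big(\frac12|u_\beta|^2+M_\beta\Big)d\alpha+\int\Big(\frac12|u_\alpha|^2+M_\alpha\Big)d\beta .
\]
Also $\int x^\perp\cdot u_\beta\,d\alpha+\int x^\perp\cdot u_\alpha\,d\beta=|\alpha||\beta|$. By Cauchy--Schwarz, the mutual winding increases at a rate at least $(|\alpha||\beta|)^2/(2I)$, where $I=\int|x|^2d(\alpha+\beta)$ is conserved. So any two positive planar vortices wind around each other forever.

\subsection*{The case of rings}
Rings have an additional axial drift, which is of order $L$ in the cores and much smaller outside. We call $\PP$ the analogue of the positive quantity above. In Section \ref{s3} we show that the conservation laws bound the fluctuations of the drift in terms of $\PP$. In Section \ref{s4} we deduce that passages occur at a rate at least proportional to $\PP/2-C_0L$. This is enough when $\PP\gg L$.

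When $\PP\lesssim L$ the rings have distinct cores. A mass of order $1/L$ may lie outside them, and it can stream past another core with angular velocity of order $-L^2$. Its contribution is then as large as the main term and has the wrong sign. In Section \ref{s5} we add two small correctors whose time derivatives turn this contribution into a sum of squares. Section \ref{s6} concludes the proofs.

\section{The velocity field and the energy}\label{s3}

From now on $\ve$ is small, and constants depend only on $k$ and $A$ unless stated otherwise. Let $\mu=\sum_j\mu_j$, $\nu_j=\mu-\mu_j$ and $\varrho_x=\min(r_x,1)$. Then $\chi\simeq\varrho^4$ and $|\chi^{(m)}|\lesssim\varrho^{4-m}$ for $m=1,2$.

Since $\omega/r$ is transported and the impulse is conserved,
\begin{equation}\label{dens}
\mu(B(x,s))\lesssim(r+s)\,s^2\ve^{-2},\qquad\int r^2d\mu\lesssim1 .
\end{equation}
For $0\le\alpha\le\mu$, splitting the integral at $s=\ve$ gives
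\begin{equation}\label{phi}
\varphi_\alpha(x):=\int\log_+\frac r{|x-y|}\,d\alpha(y)=\int_0^r\alpha(B(x,s))\frac{ds}s\le|\alpha|L+C_1(1+r).
\end{equation}

\begin{lemma}\label{BS}
We have $u=u_\mu+v$ with $v=\frac{\varphi_\mu}{2r}\,\ez+O(1/r)$. Also
\[
\GG(x,y)\le r\log_+\frac r{|x-y|}+C(r+r').
\]
\end{lemma}

\begin{proof}
We use the expansions in \cite{FS}. For $s\le1$, $F=\frac12\log\frac1s+O(1)$ and $F'=-\frac1{2s}+O(\log\frac2s)$. For $s\ge\frac16$, $0<F\lesssim s^{-3/2}$ and $|F'|\lesssim s^{-5/2}$. Let $d=|x-y|$ and $s=d^2/(rr')$.

If $d\le r/2$, then $s\le\frac12$ and $r'/r=1+O(d/r)$. Hence
\[
\tfrac1r(\partial_r\GG,-\partial_z\GG)=K(x-y)+\tfrac1{2r}\log\tfrac rd\ \ez+O(1/r),\qquad\GG=r\log\tfrac rd+O(r).
\]
If $d\ge r/2$, then $r'\le3d$ and $s\ge\frac16$. Hence $\GG\lesssim r+r'$ and $|\nabla_x\GG|/r\lesssim r'^2/d^3\lesssim1/r$. In this case also $|K(x-y)|\le2/r$.
\end{proof}

Let $\SSS$ be the list of the $2k$ ordered pairs $(\mu_i,\nu_i)$ and $(\nu_i,\mu_i)$. For $(\alpha,\beta)\in\SSS$ we write $j\in\beta$ if $\mu_j$ is one of the summands of $\beta$. Define
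\[
\PP(t)=\sum_{(\alpha,\beta)\in\SSS}\int\chi\Big(\frac12|u_\beta|^2+M_\beta\Big)d\alpha,\qquad\Lambda(t)=\log\Big(e+\frac\PP L\Big).
\]
The densities are continuous in time in every $L^p$, $p<\infty$, so $\PP$ is continuous. By Cauchy--Schwarz, for $(\alpha,\beta)\in\SSS$,
\begin{equation}\label{CS}
\int\varrho^2|u_\beta|\,d\alpha+\iiint\varrho_x^2\,\mathsf c(x,y,y')\,d\alpha(x)\,d\beta(y)\,d\beta(y')\lesssim\sqrt\PP .
\end{equation}

We introduce three nonnegative functions:
\begin{gather*}
g_i=L+C_1(1+r)-\varphi_{\mu_i},\qquad h_i(x)=\int\log_+\frac1{\sqrt L\,|x-y|}\,d\nu_i(y),\\
\lambda_i^*(x)=\int\log_+\big(\sqrt L\min(|x-y|,1)\big)\,d\nu_i(y).
\end{gather*}
As in \eqref{phi}, $g_i+h_i\lesssim L+r$.

\begin{lemma}\label{pairs}
For $(\alpha,\beta)\in\SSS$ and any disc $B$ of radius $s$,
\begin{equation}\label{ball}
\beta(B)\int_B\chi\,d\alpha\lesssim s\,(1+\sqrt\PP).
\end{equation}
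Consequently $D:=\sum_i\int\chi h_i\,d\mu_i\lesssim\Lambda$.
\end{lemma}

\begin{proof}
Let $\Pi(x)$ be the nearest point to $x$ in $\overline B$, minus the center of $B$. Put $f=\chi\,\Pi^\perp$, so that $|f|\le s\chi$. By \eqref{CS},
\[
\iint(f(x)-f(y))\cdot K(x-y)\,d\alpha\,d\beta=\int f\cdot u_\beta\,d\alpha+\int f\cdot u_\alpha\,d\beta\lesssim s\sqrt\PP .
\]
The integrand on the left equals
\[
\chi(r_x)\frac{(\Pi(x)-\Pi(y))\cdot(x-y)}{|x-y|^2}+O(s).
\]
The quotient is nonnegative everywhere and equals $1$ on $B\times B$. This proves \eqref{ball}.

Let $p(s)=\iint_{|x-y|\le s}\chi(r_x)\,d\alpha\,d\beta$. Cover the plane by discs of radius $2s$ centered on a grid of mesh $s$, and let $b_B$ be the left side of \eqref{ball}. The overlap is bounded, so $\sum_B\sqrt{b_B}\lesssim1$. Hence
\[
p(s)\le\sum_Bb_B\lesssim\min\big\{1,\ s^{1/2}(1+\sqrt\PP)^{1/2}\big\}.
\]
Finally, $D$ is a sum of $k$ integrals $\int_0^{1/\sqrt L}p(s)\,ds/s$, and each is $O(\Lambda)$.
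\end{proof}

\begin{prop}\label{energy}
At all times,
\begin{gather}
\sum_i\int\big[L(r-1)^2+r\,(g_i+h_i+\lambda_i^*)\big]\,d\mu_i\lesssim\Lambda,\label{en}\\
\int\varrho^4\,|v-V\ez|^2\,d\mu\lesssim L\Lambda.\label{drift}
\end{gather}
\end{prop}

\begin{proof}
The quantity $\mathcal E=\iint\GG\,d\mu\,d\mu-V\int r^2d\mu$ is conserved. Near $(0,1)$ we have $\GG\ge\sqrt{rr'}(\log\frac1{|x-y|}-C)$. Using \eqref{data} and $r-\frac12r^2=\frac12-\frac12(r-1)^2$, we get
\[
\mathcal E\ge\frac{kL}2+\frac{k(k-1)}2\log L-C .
\]
For an upper bound, write
\[
\log_+\tfrac1d=\tfrac12\log L+\log_+\tfrac1{\sqrt Ld}-\log_+\big(\sqrt L\min(d,1)\big).
\]
This gives $\varphi_{\nu_i}\le\frac{k-1}2\log L+h_i-\lambda_i^*+Cr$. By Lemma \ref{BS} and \eqref{dens},
\[
\mathcal E\le\sum_i\int\Big[\frac L2-\frac L2(r-1)^2-rg_i+\frac{k-1}2\,r\log L+rh_i-r\lambda_i^*\Big]d\mu_i+C .
\]
We have $\frac{k-1}2(r-1)\log L\le\frac L8(r-1)^2+C$. We also have
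\begin{equation}\label{rh}
rh_i\le\tfrac L8(r-1)^2+C\chi h_i+Cr^2 .
\end{equation}
For $r$ small or large, \eqref{rh} follows from $h_i\lesssim L+r$. For the remaining $r$ it follows from $r\lesssim\chi$. Comparing the two bounds for $\mathcal E$ and using $D\lesssim\Lambda$ gives \eqref{en} without the term $rh_i$. That term is then bounded by \eqref{rh}.

By Lemma \ref{BS},
\[
r\,|v-V\ez|\lesssim L|r-1|+g_i+h_i+\log L+r .
\]
Since $\varrho^2/r=\min(r,1/r)$ and $g_i+h_i\lesssim L+r$, it follows that
\[
\varrho^4|v-V\ez|^2\lesssim L^2(r-1)^2+Lr(g_i+h_i)+\log^2L .
\]
Integrating against $\mu_i$ gives \eqref{drift}.
\end{proof}

We can now locate the cores. Let $\rho_c=\ve^{3/4}$.

\begin{lemma}\label{cores}
There is $c_0>0$ such that the following hold.
\begin{enumerate}
\item[(i)] If $\Lambda\le c_0L$, there are points $X_j=(z_j,r_j)$ such that, with $\CC_j=B(X_j,\rho_c)$,
\[
|r_j-1|\le C\sqrt{\Lambda/L}\le\tfrac1{10},\qquad\mu_j(\Sigma\setminus\CC_j)\le C\Lambda/L\le\tfrac14 .
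\]
\item[(ii)] Let $K_*\geq1$. If $\PP\le K_*L$ and $\ve<\ve_0(K_*)$, then, with constants that also depend on $K_*$,
\[
M_{\mu_j}(x)\gtrsim\frac1{(\ve+|x-X_j|)^2},\qquad\int\frac{d\nu_j}{(\ve+|x-X_j|)^2}\lesssim L,\qquad|X_i-X_j|\simeq\frac1{\sqrt L}\quad(i\ne j).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{en} there is a point $X_j$ at which $L(r-1)^2+rg_j\lesssim\Lambda$. By \eqref{dens} and \eqref{phi},
\[
\int_\ve^{1/2}\mu_j\big(\Sigma\setminus B(X_j,s)\big)\frac{ds}s\le g_j(X_j)+C\lesssim\Lambda .
\]
So $\mu_j(\Sigma\setminus B(X_j,s))\lesssim\Lambda/\log(s/\ve)$ for $\ve<s\le\frac12$. This gives (i).

In case (ii) the same bound shows that a disc $B=B(X_j,C\ve)$ has $\mu_j(B)\ge\frac12$. By \eqref{dens} there is $c'>0$ such that the points of $B$ at distance at least $c'\ve$ from any given line have $\mu_j$-mass at least $\frac14$. Take $y\in B$, the line through $x$ and $y$, and such a point $y'$. Then
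\[
\mathsf c(x,y,y')\ge\frac{2c'\ve}{|y-y'|\,|x-y'|}\gtrsim\frac1{\ve+|x-X_j|}.
\]
This is the first bound. The second follows from $\int\chi M_{\mu_j}\,d\nu_j\le\PP$, because the region $r\le\frac14$ contributes $O(1)$. The second bound implies $|X_i-X_j|\gtrsim L^{-1/2}$. The reverse inequality comes from the term $r\lambda_i^*$ in \eqref{en}.
\end{proof}

We call the restriction of $\mu_j$ to $\CC_j$ the \emph{core} of ring $j$, and the rest its \emph{halo}. If $\Lambda>c_0L$ we declare all cores empty. In every case the halos have mass $O(\Lambda/L)$.

\section{A first lower bound for the number of passages}\label{s4}

Let $\chi_1$ be smooth, with $0\le\chi_1\le1$, $\chi_1=0$ on $(0,\frac14]$ and $\chi_1=1$ on $[\frac12,\infty)$. Put
\[
W(x,y)=\chi(r_y)\,\chi_1(r_x/r_y).
\]
Then $W=1$ when $r_x,r_y\in[\frac34,\frac54]$, and
\begin{equation}\label{W}
W(x,x)=\chi(r_x),\qquad|\partial_{r_y}^mW|\lesssim\varrho_x^{4-m},\qquad|\partial_{r_x}^mW|\lesssim\varrho_y^{4-m}\qquad(m=0,1,2).
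\end{equation}
For a vector field $w$ define
\[
\DD[w]=\sum_i\iint W(x,y)\,(w(x)-w(y))\cdot K(x-y)\,d\mu_i(x)\,d\nu_i(y).
\]

\begin{prop}\label{first}
There are constants $C_2,C$ such that the function $\RR=\PP+\DD[v]-C_2(1+\sqrt\PP)$ satisfies
\begin{equation}\label{NR}
2\pi\big(N(t_2)-N(t_1)\big)\ge\int_{t_1}^{t_2}\RR\,dt-C\qquad\text{for all }t_1\le t_2 .
\end{equation}
Moreover,
\begin{equation}\label{Dw}
|\DD[w]|\lesssim\|\varrho^2w\|_{L^2(\mu)}\,(1+\sqrt\PP).
\end{equation}
\end{prop}

\begin{proof}
Let $\theta_b=\theta-2\pi m\in[-\frac\pi2,\frac{3\pi}2)$, which is a function of $x-y$. On $\{r_x<r_y\}$ let $\tilde\theta\in(-\pi,0)$ be the smooth branch of the angle. The function $W-\chi(r_y)$ is supported in $\{r_x\le r_y/2\}$. Two integrations by parts in time give, for each pair of particles,
\begin{equation}\label{pair}
2\pi\,[n]_{t_1}^{t_2}=\int_{t_1}^{t_2}\Big(W\dot\theta+\theta_b\,\chi'(r_y)\,\dot r_y+\tilde\theta\,\frac d{dt}\big(W-\chi(r_y)\big)\Big)dt+O(1).
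\end{equation}
We integrate this against $d\alpha(x)\,d\beta(y)$, with $(\alpha,\beta)=(\mu_i,\nu_i)$, and treat the three terms in reverse order. By Lemma \ref{BS}, $\dot r=u_\alpha^r+u_\beta^r+O(1/r)$.

\smallskip
\emph{Third term.} It has the form $e_1\dot r_x+e_2\dot r_y$. On the supports of the coefficients $|\nabla\tilde\theta|\le2/r_y$. Hence $e_1$ is Lipschitz in $x$ and $e_2$ is Lipschitz in $y$, uniformly, with $|e_1|\lesssim\varrho_x^3$ and $|e_2|\lesssim\varrho_y^3$. We bound the self-induced velocities by \eqref{sym} and the mutual ones by \eqref{CS}. The term is $O(1+\sqrt\PP)$.

\smallskip
\emph{Second term.} The contributions of $u_\alpha^r(y)$ and of $O(1/r)$ are again $O(1+\sqrt\PP)$. After symmetrization in $y,y'$, the contribution of $u_\beta^r(y)$ is
\[
\frac12\iiint\chi'(r_y)\big[\theta_b(x-y)-\theta_b(x-y')\big]\frac{z_y-z_{y'}}{|y-y'|^2}\,d\alpha\,d\beta\,d\beta+O(1).
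\]
We claim that
\begin{equation}\label{angle}
\big[\theta_b(x-y)-\theta_b(x-y')\big]\frac{z_y-z_{y'}}{|y-y'|^2}\ge-\frac\pi2\,\mathsf c(x,y,y')\qquad\text{a.e.}
\end{equation}
We may assume $z_y>z_{y'}$. If $z_{y'}<z_x<z_y$, then $\theta_b(x-y')<\frac\pi2<\theta_b(x-y)$, and the left side is positive.

Otherwise $y$ and $y'$ lie on the same side of the line $\{z=z_x\}$. The bracket is then $\pm\gamma$, where $\gamma$ is the angle of the triangle at $x$. If $\gamma\le\frac\pi2$, we use $\gamma\le\frac\pi2\sin\gamma$. If $\gamma>\frac\pi2$, each of $y-x$ and $y'-x$ makes an angle at most $\pi-\gamma$ with that line, and $|y-y'|$ is the longest side. So $|z_y-z_{y'}|\le|y-y'|\sin\gamma$. In both cases \eqref{angle} follows from $\mathsf c=2\sin\gamma/|y-y'|$.

Now $\chi'\ge0$. If $r_x\ge r_y/2$, then $\chi'(r_y)\lesssim\varrho_x^2$. If $r_x<r_y/2$, then $\mathsf c\le4/r_y$, so $\chi'(r_y)\,\mathsf c\lesssim1$. By \eqref{CS}, the second term is at least $-C(1+\sqrt\PP)$.

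\smallskip
\emph{First term.} Here $\dot\theta=(u(x)-u(y))\cdot K(x-y)$ with $u=u_\alpha+u_\beta+v$. After summation over $i$, the field $v$ gives $\DD[v]$. Put $b(x,y)=(W-\chi(r_x))K(x-y)$. By \eqref{W}, $|b|\lesssim\varrho_x^3$. By \eqref{mel}, the field $u_\beta$ gives
\[
\int\chi\Big(\frac12|u_\beta|^2+M_\beta\Big)d\alpha+\iint b\cdot u_\beta(x)\,d\alpha\,d\beta-\iint b\cdot u_\beta(y)\,d\alpha\,d\beta .
\]
The middle integral is $O(\sqrt\PP)$. For the last one, Taylor's formula and \eqref{W} show that
\[
b=\partial_{r_y}W(x,x)\,(r_y-r_x)K(x-y)+b_1,
\]
where $b_1$ is uniformly Lipschitz in $y$. The field $(r_y-r_x)K(x-y)$ is a smooth function of the unoriented line through $x$ and $y$. Hence
\[
|b(x,y)-b(x,y')|\lesssim\varrho_x^3\sin\gamma+|y-y'|\lesssim|y-y'|\,(1+\varrho_x^3\,\mathsf c).
\]
By \eqref{sym} and \eqref{CS}, the last integral is $O(1+\sqrt\PP)$. The field $u_\alpha$ is treated in the same way, with the roles of $(x,\alpha)$ and $(y,\beta)$ exchanged. Summing over $i$ gives \eqref{NR}.

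Finally,
\[
\iint W\,w(x)\cdot K(x-y)\,d\alpha\,d\beta=\int\chi\,w\cdot u_\beta\,d\alpha+\iint b\cdot w(x)\,d\alpha\,d\beta,
\]
and similarly for $w(y)$. Cauchy--Schwarz gives \eqref{Dw}.
\end{proof}

Since $\DD[v]=\DD[v-V\ez]$, estimates \eqref{Dw} and \eqref{drift} yield
\begin{equation}\label{crude}
\RR\ge\PP-C\sqrt{L\Lambda}\,(1+\sqrt\PP)\ge\tfrac12\PP-C_0L .
\end{equation}

\section{Improvement of the lower bound}\label{s5}

We use the scales
\[
\rho_c\ll\sigma=L^{-10}\ll\rho_0=L^{-5/4}\ll\ell=L^{-3/4}\ll\ell_1=L^{-3/5}\ll L^{-1/2},
\]
and the time step $\delta=L^{-8/5}$.

\begin{prop}\label{block}
There is $c>0$ such that $\int_J\RR\,dt\ge cL\delta$ for every interval $J\subset[0,\infty)$ of length $\delta$.
\end{prop}

The proof occupies this section. Let $K_*\ge2C_0+2$ be a large constant, to be fixed in Section \ref{bad}. Call a time \emph{regular} if $\PP\le K_*L$.

If $\int_J\PP\ge K_*L\delta$, the proposition follows from \eqref{crude}. So assume $\int_J\PP<K_*L\delta$, and let $t_0\le t_1$ be the first and last regular times in the closure of $J$. On $J\setminus[t_0,t_1]$ we have $\RR\ge L$ by \eqref{crude}. It remains to treat $[t_0,t_1]$. In Sections \ref{setup}--\ref{bad}, $\ve_0$ depends on $K_*$, but the constants in the estimates do not, except where indicated.

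\subsection{Frozen centers}\label{setup}
Let $\zeta$ be smooth and nonincreasing, with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. Put
\[
a_j(t)=X_j(t_0)+V(t-t_0)\ez .
\]
By Lemma \ref{cores}(ii), $|a_i-a_j|\gg\ell_1$ for $i\ne j$.

Take $f=\zeta(8|x-a_j|/\ell)$. By \eqref{sym}, \eqref{CS} and \eqref{drift},
\[
\Big|\frac d{dt}\int f\,d\mu_j\Big|=\Big|\int\nabla f\cdot(u_{\mu_j}+u_{\nu_j}+v-V\ez)\,d\mu_j\Big|\lesssim\ell^{-2}+\ell^{-1}(\sqrt\PP+\sqrt L).
\]
The integral of the right side over $J$ is at most $C\delta(\ell^{-2}+\ell^{-1}\sqrt{K_*L})=o(1)$. Hence $\mu_j(B(a_j,\ell/4))\ge\frac34$ on $[t_0,t_1]$. It follows that
\[
|X_j-a_j|\le\ell/2\qquad\text{whenever }\Lambda\le c_0L .
\]
In particular, for $(\alpha,\beta)\in\SSS$ and $j\in\beta$, only halos contribute to $\alpha$ near $a_j$:
\begin{equation}\label{foreign}
\alpha\big(B(a_j,2\ell_1)\big)\lesssim\Lambda/L\qquad\text{on }[t_0,t_1].
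\end{equation}
We attach two correctors to each such triple $(\alpha,\beta,j)$. We write $Z_j(x)=\zeta(|x-a_j|/\ell_1)$ and $\rho=|x-X_j|$.

\subsection{The first corrector}
This one accounts for the stream of speed $V$ seen from a core. Let $S$ be smooth, odd and bounded, with $0\le S'\le1$, $S'=1$ on $[-1,1]$, and $S'$ compactly supported. Define
\[
Y_j(x)=\ell\,S\Big(\frac{z-a_j^z}\ell\Big)Z_j(x),\qquad s_j(x)=S'\Big(\frac{z-a_j^z}\ell\Big)Z_j(x)\in[0,1],\qquad H=-V\int Y_j\,d\alpha .
\]
Then $\nabla Y_j=s_j\ez+O(\ell/\ell_1)$ and $|\nabla^2Y_j|\lesssim1/\ell$. We have
\[
\dot H=-V\int\nabla Y_j\cdot(u_\alpha+u_\beta+v-V\ez)\,d\alpha .
\]
By \eqref{sym} and \eqref{foreign}, the field $u_\alpha$ contributes $O(\Lambda/\ell)$. On the support of $Y_j$ we have $\int|u_\beta|\,d\alpha\lesssim\sqrt{\Lambda\PP/L}$ and $|v|\lesssim L$. Therefore
\begin{equation}\label{H}
\dot H=\int\big(V^2s_j-Vs_ju_\beta^z-V\nabla Y_j\cdot v\big)\,d\alpha+O\Big(L^{-3/20}\big(\sqrt{L\Lambda\PP}+L\Lambda\big)\Big),
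\end{equation}
and
\begin{equation}\label{Hcrude}
|\dot H|\lesssim\sqrt{L\Lambda\PP}+L\Lambda,\qquad|H|\lesssim\ell\Lambda .
\end{equation}

\subsection{The second corrector}
This one removes the dependence of $M_\beta$ on the shape of the core. Identify $x$ with the complex number $z+ir$, so that $K(x)=i/\bar x$. Let $\kappa(\rho)=1-\zeta(2\rho/\rho_0)$, and define
\[
G(x,y)=\frac{Z_j(x)Z_j(y)\,\kappa(|x-y|)}{(x-y)^2},\qquad f(x,y,y')=\frac14\operatorname{Im}\big[G(x,y)(y-y')^2\big]\,\zeta\Big(\frac{|y-y'|}\sigma\Big),
\]
\[
Q=\iiint f\,d\alpha(x)\,d\mu_j(y)\,d\mu_j(y').
\]
Clearly $|Q|\lesssim\sigma^2\rho_0^{-2}$. Let $\mu_j^c$ be the core of ring $j$, and $M_j^c=M_{\mu_j^c}$.

\begin{lemma}\label{Q}
On $[t_0,t_1]$,
\[
\dot Q=\int Z_j\,\kappa(\rho)\Big(\frac1{2\rho^2}-M_j^c\Big)d\alpha+O\big(L^{1/2}\Lambda^2+\sqrt\PP\big),
\]
where the integral is omitted if $\Lambda>c_0L$. In addition, $M_j^c\le2/\rho^2$ where $\kappa\neq0$.
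\end{lemma}

\begin{proof}
The first derivatives of $f$, including the time derivative, are $O(\sigma\rho_0^{-2})$. Hence the motion of $a_j$, the drift $v$, the field $u_\beta$ at $x$, and the field $u_{\nu_j}$ at $y$ and $y'$ contribute $O(\sigma\rho_0^{-2}(L+\sqrt\PP))$. Since $|\nabla_x^2f|\lesssim\sigma^2\rho_0^{-4}$, the field $u_\alpha$ at $x$ contributes $O(1)$ by \eqref{sym}.

It remains to consider $u_{\mu_j}$ at $y$ and $y'$. We symmetrize each of these two terms as in \eqref{sym}, which introduces a third point $y''$ of ring $j$. The resulting integrand is $O(\rho_0^{-2})$, because $|\nabla^2f|\lesssim\rho_0^{-2}$. By \eqref{foreign}, the configurations in which one of $y,y',y''$ is in the halo contribute
\[
O\big(\rho_0^{-2}\Lambda^2/L^2\big)=O(L^{1/2}\Lambda^2).
\]
This finishes the proof if the core is empty.

For $y,y'\in\CC_j$ we may replace $f$ by $\frac14\operatorname{Im}[G(x,X_j)(y-y')^2]$. The second derivatives of the difference in $(y,y')$ are $O(\rho_c\rho_0^{-3})$. Let $m_j=|\mu_j^c|=1+O(\Lambda/L)$, and put
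\[
\mathfrak a=\iint\frac{y-y'}{\ \overline{y-y'}\ }\,d\mu_j^c\,d\mu_j^c .
\]
With $\dot y=u_{\mu_j^c}(y)$ we have $\int\dot y\,d\mu_j^c=0$. Hence
\[
2\iint(y-y')(\dot y-\dot y')\,d\mu_j^c\,d\mu_j^c=4m_j\int y\,\dot y\,d\mu_j^c=2i\,m_j\,\mathfrak a .
\]
So the remaining contribution is $\frac{m_j}2\int Z_j\,\kappa(\rho)\operatorname{Re}[\mathfrak a/(x-X_j)^2]\,d\alpha$.

On the other hand, $\mathsf c^2/4=\sin^2\gamma'/|x-y'|^2$, where $\gamma'$ is the angle of the triangle at $y$. Writing $\sin^2\gamma'=\frac12(1-\cos2\gamma')$, we get for $\rho\ge\rho_0/2$
\[
M_j^c(x)=\frac{m_j^2}{2\rho^2}-\frac12\operatorname{Re}\frac{\mathfrak a}{(x-X_j)^2}+O(\rho_c\rho_0^{-3}).
\]
Replacing $m_j$ by $1$ costs $O(\rho_0^{-2}\Lambda^2/L^2)$ after integration. The formula for $\dot Q$ follows. The last assertion holds because $\mathsf c^2/4\le|x-y'|^{-2}$.
\end{proof}

Let $\Phi$ be the sum of $H+Q$ over all triples $(\alpha,\beta,j)$. Define
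\[
\widetilde M_\beta=M_\beta+\sum_{j\in\beta}Z_j\,\kappa\Big(\frac1{2\rho^2}-M_j^c\Big),
\]
with $\widetilde M_\beta=M_\beta$ if $\Lambda>c_0L$. The functions $Z_j$ have disjoint supports, on which $\chi=1$. Since $M_j^c\le M_\beta$ and $M_j^c\le2/\rho^2$ where $\kappa\neq0$,
\begin{equation}\label{Mt}
\widetilde M_\beta\ge\tfrac14M_\beta\quad\text{everywhere},\qquad\widetilde M_\beta\ge\frac1{2\rho^2}\quad\text{where }Z_j\kappa=1 .
\end{equation}

\subsection{Times that are not regular}\label{bad}
By \eqref{crude}, \eqref{Hcrude}, Lemma \ref{Q} and \eqref{Mt},
\[
\RR+\dot\Phi\ge\tfrac14\PP-C\sqrt{L\Lambda\PP}-CL\Lambda^2 .
\]
The constant $C$ does not depend on $K_*$, and $\Lambda=\log(e+\PP/L)$. We now fix $K_*$ so large that the right side is at least $L$ whenever $\PP>K_*L$.

\subsection{Regular times}
From here on, constants may depend on $K_*$. At a regular time $\Lambda\lesssim1$, and the halos have mass $O(1/L)$. For $(\alpha,\beta)\in\SSS$ and $j\in\beta$, Lemma \ref{cores}(ii) gives
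\begin{equation}\label{reg}
\int\frac{d\alpha}{(\ve+\rho)^2}\lesssim L,\qquad\alpha(\rho\le s)\lesssim Ls^2\quad(s\ge\ve).
\end{equation}

Let $\lambda_j=\varphi_{\mu_j^c}/(2r)$ be the drift created by the $j$-th core. By Lemma \ref{BS} and \eqref{phi},
\[
v=\sum_j\lambda_j\,\ez+v^h,\qquad|v^h|\lesssim1+1/r .
\]
We have $0\le\lambda_j\lesssim L$ everywhere. Moreover $\lambda_j$ vanishes unless $r\gtrsim1+\rho$, and
\begin{equation}\label{lam}
\lambda_j+\rho\,|\nabla\lambda_j|\lesssim\log(2+1/\rho)\qquad\text{for }\rho\ge2\rho_c .
\end{equation}
Splitting at $\rho=L^{-2}$ and using \eqref{reg} and \eqref{foreign}, we obtain
\begin{equation}\label{lamint}
\int\lambda_j\,d\alpha\lesssim\log L,\qquad\int_{\rho\ge4\rho_c}\frac{\lambda_j}\rho\,d\alpha\lesssim\sqrt L\log L,\qquad\int_{B(a_j,2\ell_1)}|v|\,d\alpha\lesssim\frac{\log L}L .
\end{equation}
The last bound shows that the term containing $v$ in \eqref{H} is $o(L)$.

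\begin{lemma}\label{D}
Let $\mathcal A_j=\{4\rho_c\le|x-X_j|\le\ell/2\}$. At a regular time,
\[
\DD[v]\ge-V\sum_{(\alpha,\beta)\in\SSS}\ \sum_{j\in\beta}\int_{\mathcal A_j}K^z(x-X_j)\,d\alpha-o(L).
\]
\end{lemma}

\begin{proof}
By \eqref{Dw}, $\DD[v^h]=O(\sqrt L)$. The expression $(\lambda_j(x)-\lambda_j(y))K^z(x-y)$ is symmetric in $x$ and $y$. So the rest of $\DD[v]$ is the sum, over all triples $(\alpha,\beta,j)$, of
\[
\DD_{\alpha j}=\iint W'\,(\lambda_j(x)-\lambda_j(y))\,K^z(x-y)\,d\alpha(x)\,d\beta(y),
\]
where $W'$ is $W(x,y)$ or $W(y,x)$. We split the integral into four parts.

\smallskip
(a) \emph{$\rho\le4\rho_c$.} Here $\int|x-y|^{-1}d\beta(y)\lesssim1/\ve$. By \eqref{reg} the contribution is $O(L^2\rho_c^2/\ve)=o(1)$. In the remaining parts $\rho\ge4\rho_c$.

\smallskip
(b) \emph{$y$ in a halo.} We have $|\lambda_j(x)-\lambda_j(y)|\lesssim L|x-y|/\rho$. This follows from \eqref{lam} if $|x-y|\le\rho/2$, and from $\lambda_j\lesssim L$ otherwise. The contribution is $O(\int\rho^{-1}d\alpha)=O(\sqrt L)$.

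\smallskip
(c) \emph{$y$ in a core $\CC_l$, $l\ne j$.} Here $|y-X_j|\gtrsim L^{-1/2}$. The same dichotomy, now centered at $y$, bounds the integrand by $C\sqrt L\,(\log L+\lambda_j(x))$. By \eqref{lamint} the contribution is $O(\sqrt L\log L)$.

\smallskip
(d) \emph{$y$ in the core $\CC_j$.} The term $\lambda_j(x)$ contributes $O(\sqrt L\log L)$ by \eqref{lamint}. By \eqref{en} and \eqref{phi},
\begin{equation}\label{speed}
\int\Big|\lambda_j-\frac L{2r_j}\Big|\,d\mu_j^c\lesssim1 .
\end{equation}
So we may replace $\lambda_j(y)$ by $L/(2r_j)$ and $|\mu_j^c|$ by $1$, at a cost $O(\sqrt L)$. Replacing $K(x-y)$ by $K(x-X_j)$ costs $O(L^2\rho_c)$. Replacing $W'$ by $1$ costs $O(1)$, since $W'\ne1$ only for halo points $x$ with $\rho\gtrsim1$.

\smallskip
Altogether,
\[
\DD_{\alpha j}=-\frac L{2r_j}\int_{\rho\ge4\rho_c}K^z(x-X_j)\,d\alpha+o(L).
\]
Halo points with $\rho\ge\ell/2$ contribute $O(1/\ell)=o(L)$. On $\mathcal A_j$ we may replace $L/(2r_j)$ by $V$, because $r_j=1+O(L^{-1/2})$.

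Each core $\CC_l$ of $\alpha$ contributes $-\frac L{2r_j}K^z(X_l-X_j)+o(L)$. The triple $(\beta,\alpha,l)$ contains the same term with $j$ and $l$ exchanged. These two terms add up to
\[
\frac L2\,\frac{r_l-r_j}{|X_l-X_j|^2}\Big(\frac1{r_j}-\frac1{r_l}\Big)=\frac L2\,\frac{(r_l-r_j)^2}{r_jr_l\,|X_l-X_j|^2}\ge0 .\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{block}]
At a regular time, \eqref{H} and Lemmas \ref{Q} and \ref{D} give
\[
\RR+\dot\Phi\ge\sum_{(\alpha,\beta)\in\SSS}\int I_\beta\,d\alpha-o(L),
\]
where
\[
I_\beta=\chi\Big(\frac12|u_\beta|^2+\widetilde M_\beta\Big)+\sum_{j\in\beta}\Big(V^2s_j-Vs_ju_\beta^z-V\,{\bf 1}_{\mathcal A_j}K^z(x-X_j)\Big).
\]
We claim that $I_\beta\ge0$. Away from the supports of the $Z_j$ this is clear. On the support of $Z_j$ we have $\chi=1$, and there are three cases. Note that $s_j=Z_j=1$ on $\mathcal A_j$.

\begin{itemize}
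\item Outside $\mathcal A_j$, we have $\frac12|u_\beta|^2-Vs_ju_\beta^z+V^2s_j\ge V^2(s_j-\frac12s_j^2)\ge0$.
\item On $\mathcal A_j\cap\{\rho\ge\rho_0\}$, the second bound in \eqref{Mt} gives
\[
I_\beta\ge\tfrac12|u_\beta-V\ez|^2+\tfrac12|K(x-X_j)-V\ez|^2\ge0 .
\]
\item On $\mathcal A_j\cap\{\rho\le\rho_0\}$, the first bound in \eqref{Mt} and Lemma \ref{cores}(ii) give $I_\beta\ge c\rho^{-2}-V\rho^{-1}$. This is nonnegative because $V\rho_0\to0$.
\end{itemize}

On the cores of $\alpha$ we have $I_\beta\ge M_\beta\gtrsim L$, by Lemma \ref{cores}(ii). Thus $\RR+\dot\Phi\ge cL$ at regular times. By Section \ref{bad}, the same holds at almost every time in $[t_0,t_1]$.

The times $t_0$ and $t_1$ are regular, so $|\Phi(t_0)|+|\Phi(t_1)|\lesssim\ell$. Hence
\[
\int_J\RR\,dt\ge cL\delta-C\ell .
\]
Since $L\delta=L^{-3/5}\gg\ell$, the proposition follows.
\end{proof}

\section{Conclusion of the proofs}\label{s6}

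\begin{proof}[Proof of Theorem \ref{teo1}]
Divide $[t_1,t_2]$ into intervals of length $\delta$ and one shorter interval. On the shorter one, $\int\RR\ge-C_0L\delta\ge-1$ by \eqref{crude}. Estimate \eqref{main} follows from \eqref{NR} and Proposition \ref{block}.

If $k=2$, the list $\SSS$ contains each of $(\mu_1,\mu_2)$ and $(\mu_2,\mu_1)$ twice. The same proof then applies to $i=1$ or $i=2$ alone, with one copy of each pair. This gives the bound for $N_{12}$ and for $N_{21}$.

For the last assertion we fix $\ve$. The inequality of Feng and \v Sver\'ak \cite{FS} states that
\[
\|u\|_\infty\lesssim\|\omega/r\|_\infty^{1/2}\Big(\int_\Sigma|\omega|\Big)^{1/4}\Big(\int_\Sigma r^2|\omega|\Big)^{1/4}.
\]
So $u$ is bounded uniformly in time. By \eqref{pair},
\[
|n(t;x,y)|\le C+C_\ve\int_0^t\Big(1+\frac1{|x(s)-y(s)|}\Big)ds .
\]
By \eqref{dens}, $\iint|x-y|^{-3/2}\,d\mu\,d\mu\le C_\ve$ at all times. Hence the functions $n(t;\cdot,\cdot)/t$, $t\ge1$, are bounded in $L^{3/2}(\mu_i(0)\otimes\mu_j(0))$, and so are uniformly integrable. The reverse Fatou lemma and \eqref{main} give
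\[
\sum_{i\ne j}\iint\limsup_{t\to\infty}\frac{n(t;x,y)}t\,d\mu_i(0)\,d\mu_j(0)\ge cL .
\]
The assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo2}]
Let $\pi_\ve(\tau)=\PP(t_\ve+\tau/L)/L$. By \eqref{NR} and \eqref{crude}, $\pi_\ve$ is bounded in $L^1(0,T)$. Pick a time at which $\pi_\ve\le C$. By Lemma \ref{cores} we can choose $z_\ve$ so that the rescaled points $X_j$ are bounded at that time.

Denote the rescaled variable by $q$. For $f\in C_c^2(\R^2)$ and small $\ve$,
\begin{equation}\label{weak}
\frac d{d\tau}\int f(q)\,d\mu_i=\frac1{\sqrt L}\int\nabla f(q)\cdot(u_{\mu_i}+u_{\nu_i}+v-V\ez)\,d\mu_i .
\end{equation}
By \eqref{sym}, \eqref{CS} and \eqref{drift}, the right side is at most
\[
C\|\nabla^2f\|_\infty+C\|\nabla f\|_\infty(1+\sqrt{\pi_\ve})
\]
in absolute value, and so it is bounded in $L^2(0,T)$. Taking $f=\zeta(|q|/R)$ with $R$ large shows that the rescaled measures are tight, uniformly in $\tau$. General $f$ show that they are equicontinuous. A subsequence therefore converges weakly, uniformly in $\tau$.

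By Fatou's lemma, $\pi=\liminf\pi_\ve$ is integrable. For every $\tau$ with $\pi(\tau)<\infty$, the limits are Dirac masses by Lemma \ref{cores}(i). By continuity they are Dirac masses $\delta_{q_j(\tau)}$ for all $\tau$, with $q_j$ continuous. Apply \eqref{ball} to a disc containing two cores. This gives $|q_i-q_j|^{-1}\lesssim1+\sqrt\pi$ a.e., so the right side of \eqref{ode} is in $L^2(0,T)$.

Fix a unit vector $e$ and a time interval, and let $f(q)=e\cdot q$ near the trajectory of $q_i$ on that interval. Fix $K_*$ and consider the times with $\pi_\ve\le K_*$. On this set the rescaled $X_j$ converge uniformly to $q_j$, and the three parts of \eqref{weak} behave as follows.

\begin{itemize}
\item The field $u_{\mu_i}$ contributes $O(1/L)$. Indeed, the symmetrized integrand is bounded and vanishes on $\CC_i\times\CC_i$.
\item The halo of ring $i$ contributes $O(1)$ to $\int\nabla f\cdot u_{\nu_i}\,d\mu_i$, by Cauchy--Schwarz. The core contributes
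\[
-\int e\cdot u_{\mu_i^c}\,d\nu_i=\sum_{j\ne i}e\cdot K(X_i-X_j)+O(1),
\]
by \eqref{reg} and Cauchy--Schwarz on the halos.
\item By \eqref{speed} and \eqref{lam},
\[
\int\nabla f\cdot(v-V\ez)\,d\mu_i=\Big(\frac L{2r_i}-\frac L2\Big)e\cdot\ez+O(\log L).
\]
\end{itemize}

Thus on $\{\pi_\ve\le K_*\}$ the difference between \eqref{weak} and the $e$-component of the right side of \eqref{ode} tends to zero uniformly. The complementary set has measure $O(1/K_*)$. By the $L^2$ bounds, both expressions have integral $O(K_*^{-1/2})$ over it. Letting $\ve\to0$ and then $K_*\to\infty$, we find that $q$ solves \eqref{ode} in integral form.

The Hamiltonian is constant on each collision-free interval, and $q$ is bounded. So no such interval can end in a collision, and $q$ is collision-free on $[0,T]$.
\end{proof}

\end{document}
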